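\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\hex}{h_{ex}}
\newcommand{\dd}{\mathsf d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\hmu}{\hat\mu}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Stable solutions for $2$d Ginzburg-Landau]{Structure and maximal vorticity of stable solutions for the $2$d Ginzburg-Landau functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A superconductor $\Omega\subset\R^2$ in an applied field $\hex$ has many stable vortex states, and these are expected to carry at most about $\hex|\Omega|/2\pi$ vortices. Earlier work constructs such states. We study the converse problem, for small $\ep$ and all fields $0\le\hex\le c\,\ep^{-2}$. We consider any stable solution whose vortex cores do not form large clusters at the scale $\ep$, and we assume no bound on its energy. This includes every local minimizer whose energy cannot be lowered within a disc of the size of a core.

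We prove that all zeros of such a solution are simple and of degree $+1$, that they lie at distance at least $c\,\hex^{-1/2}$ from one another and from the boundary, and that their number is at most
\[
\frac{\hex|\Omega|}{2\pi}+C\sqrt{\hex}.
\]
The leading term is attained whenever $1\ll\hex\ll\ep^{-2}$, and there are no vortices when $\hex$ is small. The proof rests on an exact formula for the trace of the second variation over the translations of a group of vortices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain, and let $\ep>0$ and $\hex\ge0$. The Ginzburg-Landau energy of $(u,A)\in H^1(\Omega;\C)\times H^1(\Omega;\R^2)$ is
\[
GL_\ep(u,A)=\frac12\int_\Omega|(\nabla-iA)u|^2+|\curl A-\hex|^2+\frac{(1-|u|^2)^2}{2\ep^2}.
\]
We call a critical point a \emph{stable solution} if the second variation is nonnegative on $H^1\times H^1$. Every local minimizer is a stable solution. The zeros of $u$ are its vortices.

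The number and distribution of the vortices of global minimizers are well understood; see \cite{SS07,SS12}. Superconductors are hysteretic, however, and an observed state is in general only locally minimizing. Local minimizers with a prescribed number $N$ of vortices were found in \cite{DL,Se99}, \cite[Chapter 11]{SS07} and \cite{CS}. Contreras and Jerrard \cite{CJ} reached every $N\le\frac{\hex}{2\pi}(|\Omega|-\hex^{-1/4})$, for fields between a large constant and a multiple of $\ep^{-1/12}$. They also record the expectation, suggested by the mean-field model of \cite{CRS}, that
\[
N^*:=\frac{\hex|\Omega|}{2\pi}
\]
is the largest number of vortices that the field can hold, and they point to the description of all stable equilibria as the goal of the theory.

Constructions cannot settle these two questions. One has to start from an arbitrary stable solution and decide whether it can contain antivortices, close pairs of vortices, or more trapped flux than the applied field supplies. Several results go in this direction. Jimbo and Sternberg \cite{JS} excluded nontrivial stable solutions when $\hex=0$ and $\Omega$ is convex. For the model without magnetic field and energies $O(|\log\ep|)$, Serfaty \cite{Se05} showed that stability passes to the renormalized energy, and deduced a nonexistence theorem for the Neumann problem. Sandier and Serfaty \cite{SS03} derived equilibrium conditions for limiting vorticity measures, and Rodiac \cite{Ro} added stability conditions under an assumption of energy convergence. Very recently Liu and Zhao \cite{LZ} classified the stable solutions without magnetic field in the plane whose modulus tends to one at infinity.

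The asymptotic results among these share two features:
\begin{itemize}
\item They begin with a global energy bound, which provides compactness.
\item They read stability from a limiting object. The renormalized energy serves this purpose when $N$ is bounded. When $N$ diverges, the limit is a measure in which individual vortices can no longer be seen.
\end{itemize}
Here we work at fixed $\ep$ with one or two vortices at a time, and $N$ may be as large as a multiple of $\ep^{-2}$. The main new elements are the following.
\begin{itemize}
\item[1.] We translate a chosen set of vortices, correct this variation by solving a London equation, and add the second variations in the two coordinate directions. The result is an exact formula. Its main term is the degree of each vortex times the field produced by everything else. Translation modes are classical test functions \cite{JS,GS}, and the harmonicity of the interaction of point vortices, familiar from Earnshaw's theorem, is exploited in \cite{Se05}.
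\item[2.] The formula has a remainder of favorable sign which detects the boundary, other vortices and strong currents. It yields a disc around each vortex that is large enough for all errors to be negligible, and this replaces an energy bound. The off-diagonal part of the formula then separates the vortices. In \cite{RNS,CJ}, separation is proved by moving a vortex to a better location, which requires minimality. Deriving it from stability has a precedent for Allen-Cahn interfaces \cite{WW}.
\item[3.] A vortex cannot rest in a strong current. The induced field therefore obeys a maximum principle against barriers whose slope is a large multiple of $\sqrt{\hex}$, much as for the equations studied in \cite{IS}. This determines the sign of the vortices and bounds their number.
\end{itemize}

\subsection{Main result}
Our only hypothesis besides stability concerns the scale $\ep$:
\begin{equation}\label{H}
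\frac1{\ep^2}\int_{\Omega\cap B(x,L\ep)}(1-|u|^2)^2\le E\qquad\text{for every $x\in\bar\Omega$ with }|u(x)|\le\frac12 .
\end{equation}
A single vortex contributes about $2\pi$ to this integral. Thus \eqref{H} says that boundedly many cores lie within distance $L\ep$ of any given core. The bound $E$ is arbitrary. Nothing is assumed about the signs of the vortices, their total number, the total energy, or the currents away from the cores.

\begin{theorem}\label{T}
For every $E>0$ there are positive constants $L,\ep_0,c_0,C_0$, depending only on $\Omega$ and $E$, with the following property. Assume that
\[
0<\ep<\ep_0,\qquad 0\le\hex\le c_0\ep^{-2},
\]
and let $(u,A)$ be a stable solution satisfying \eqref{H}. Then $u$ has finitely many zeros $a_1,\dots,a_N$, where $N\ge0$, and:
\begin{itemize}
\item[(i)] every zero is nondegenerate and has degree $+1$, and $|u|>\frac12$ outside the discs $B(a_i,C_0\ep)$;
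\item[(ii)] $\hex|a_i-a_j|^2\ge c_0$ for $i\ne j$, and $\hex\dist(a_i,\partial\Omega)^2\ge c_0$ for all $i$;
\item[(iii)] $N^*-C_0\ep^{-1}\le N\le N^*+C_0\sqrt{\hex}$.
\end{itemize}
\end{theorem}

The scale in (ii) is optimal when $N$ is comparable to $N^*$. If $1\ll\hex\ll\ep^{-2}$ and $L\to\infty$, the proof gives $|a_i-a_j|\ge(\sqrt2-o(1))\hex^{-1/2}$, which is a little more than half the spacing of the Abrikosov lattice at this field.

Hypothesis \eqref{H} is automatic in two standard situations. We say that $(u,A)$ is \emph{$R$-minimizing} if $GL_\ep(u,A)\le GL_\ep(u',A)$ whenever $u'=u$ outside some disc of radius $R\ep$. This holds for global minimizers, and whenever $u$ minimizes $GL_\ep(\cdot,A)$ in an $L^2$ ball of radius $4R\ep$ around $u$. We check in Section \ref{S.min} that it holds for the solutions of \cite{CJ}.

\begin{prop}\label{P.H}
{\rm(a)} For every $L$ there are $R,\ep_1,c_1>0$ such that every $R$-minimizing solution with $\ep<\ep_1$ and $\hex\le c_1\ep^{-2}$ satisfies \eqref{H} with $E=7$.

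{\rm(b)} For every $E'$ there is $E$ such that, for every $L$ and all sufficiently small $\ep$, every solution with $\hex\le E'$ and $GL_\ep(u,A)\le E'|\log\ep|$ satisfies \eqref{H}.
\end{prop}

Fix the value of $R$ that corresponds to the constant $L$ of Theorem \ref{T} for $E=7$. The theorem then describes all stable $R$-minimizing solutions, and it identifies their maximal vorticity.

\begin{cor}\label{C.max}
Let $N_{\max}$ be the largest number of zeros of a stable $R$-minimizing solution. If $\ep\to0$ and $1\ll\hex\ll\ep^{-2}$, then $N_{\max}/N^*\to1$.
\end{cor}

At the other end of the range, (ii) shows that there are no vortices when $\hex$ is small. This excludes permanent currents without a convexity assumption.

\begin{cor}\label{C.perm}
Let $\hex=0$ and $E'>0$. For small $\ep$, every stable solution with $GL_\ep(u,A)\le E'|\log\ep|$ is gauge equivalent to $(1,0)$.
\end{cor}

We have not removed hypothesis \eqref{H}. It serves only to identify blow-ups at the scale $\ep$, because the known classifications of entire solutions need a condition at infinity. For general $E$ we use the preprint \cite{LZ}, whose proof includes a step verified by interval arithmetic. For $E<8\pi$, and in particular for $R$-minimizing solutions, the classical results of \cite{BMR,Mi,Sa} suffice. We also do not determine whether $N_{\max}$ can exceed $N^*$ by a multiple of $\sqrt{\hex}$.

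Section \ref{S.proof} deduces Theorem \ref{T} from four propositions, which are proved in Sections \ref{S.core}--\ref{S.field}. Section \ref{S.min} contains the proofs of Proposition \ref{P.H} and the corollaries.

\section{Proof of Theorem \ref{T}}\label{S.proof}

We write $\langle z,w\rangle=\operatorname{Re}(\bar zw)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\dd(x)=\dist(x,\partial\Omega)$, and
\[
D=\nabla-iA,\qquad h=\curl A,\qquad j=\langle iu,Du\rangle,\qquad P=1-|u|^2 .
\]
We set $P=1$ outside $\Omega$. A critical point is smooth in a suitable gauge and satisfies
\begin{equation}\label{GL}
-D\cdot Du=\ep^{-2}Pu,\quad -\nabla^\perp h=j\quad\text{in }\Omega,\qquad \nu\cdot Du=0,\quad h=\hex\quad\text{on }\partial\Omega .
\end{equation}
Its vorticity is
\[
\mu:=\curl j+h=-\Delta h+h=2\langle iD_1u,D_2u\rangle+hP .
\]
Its stress tensor
\[
\mathsf S=\big(\langle D_ku,D_lu\rangle\big)_{k,l}-\tfrac12\Big(|Du|^2+\frac{P^2}{2\ep^2}-h^2\Big)\mathrm{Id}
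\]
is divergence free. See \cite[Chapter 3]{SS07} for these facts.

If Theorem \ref{T} fails for some $E$, then for every $n$ it fails with $L=C_0=n$ and $\ep_0=c_0=1/n$. It is therefore enough to take a sequence of stable solutions satisfying \eqref{H}, with
\[
\ep\to0,\qquad \ep^2\hex\to0,\qquad L\to\infty,
\]
and to prove (i)--(iii) along a subsequence, with constants independent of $n$. We consider such a sequence until the end of Section \ref{S.field}, and we omit the index $n$. All assertions are for large $n$. Constants $c,C$ and error terms $o(1)$ are uniform over the vortices.

\subsection{Ingredients in the proof}

\subsubsection{Vortex cores}
Let $U$ be the radial solution of degree one of $-\Delta U=(1-|U|^2)U$ in $\R^2$. Recall that $\nabla U$ is everywhere invertible, that $|\nabla U|\le C/|x|$, and that $1-|U|^2\sim|x|^{-2}$ at infinity.

\begin{prop}\label{P.core}
We have $|u|\le1$ and $|Du|+|h-\hex|\le C/\ep$. The zeros $a_1,\dots,a_N$ of $u$ are nondegenerate, with degrees $d_i=\pm1$, and $\dd(a_i)/\ep\to\infty$. In suitable gauges, $\ep A(a_i+\ep\,\cdot)\to0$ locally uniformly, and $u(a_i+\ep\,\cdot)$ is $o(1)$-close in $C^1_{loc}$ to $U$ or $\bar U$. There is $R_0\ge1$ such that $|u|>\frac12$ outside the discs $B(a_i,R_0\ep)$.
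\end{prop}

We call these discs the cores. Put $\sigma=\max(|u|^2,\frac14)^{-1}$ and
\begin{equation}\label{lin}
\hmu:=\curl(\sigma j)+h=-\dv(\sigma\nabla h)+h .
\end{equation}
Where $u=|u|e^{i\vartheta}$ and $|u|>\frac12$, we have $\sigma j=\nabla\vartheta-A$. Hence
\begin{equation}\label{hmu}
\hmu=0\text{ outside the cores},\qquad|\hmu|\le C\ep^{-2},\qquad\int_{B(a_i,R_0\ep)}\hmu=2\pi d_i .
\end{equation}
Since $1\le\sigma\le4$, equation \eqref{lin} obeys the Caccioppoli and Harnack inequalities, and interior and boundary H\"older estimates with a fixed exponent $\gamma>0$ \cite[Chapter 8]{GT}. Moreover, by \cite{DM}, the Dirichlet Green function of $-\dv(\sigma\nabla\,\cdot)$ in a disc $B(a,\varrho)$ satisfies
\begin{equation}\label{green}
0\le\cG(x,y)\le C\log\frac{4\varrho}{|x-y|},\qquad\|\nabla\cG(\cdot,y)\|_{L^{2,\infty}}\le C .
\end{equation}
By the Poincar\'e inequality and local boundedness, the second bound implies that $\cG(\cdot,y)$ has oscillation at most $C$ on $\{t\le|x-a|\le2t\}$ whenever $4|y-a|\le t\le\varrho/4$.

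\subsubsection{A trace formula}
Let $\cK(x)=\frac1{2\pi}K_0(|x|)$ be the fundamental solution of $1-\Delta$ in $\R^2$. Here $K_0$ and $K_2$ are the modified Bessel functions, so that $K_2(t)=K_0''(t)-K_0'(t)/t>0$ and $K_2(t)\sim2t^{-2}$ as $t\to0$. For $\eta\in C_c^\infty(\Omega)$ define
\begin{equation}\label{Tdef}
g=\cK*(\eta\mu),\qquad T(\eta)=\int_\Omega|\nabla\eta|^2\big(|Du|^2-|j|^2\big)+\int_\Omega\eta\mu\,(\eta h-g).
\end{equation}
Stability enters the rest of the proof only through the next result, which holds for all $\ep$ and $\hex$ and does not use \eqref{H}.

\begin{prop}\label{P.trace}
For every stable solution and every $\eta\in C_c^\infty(\Omega)$,
\begin{equation}\label{tr1}
T(\eta)\ge\int_{\R^2\setminus\supp\eta}P\,|\nabla^2g|^2\ge0 .
\end{equation}
If $\eta,\eta'\in C_c^\infty(\Omega)$ have disjoint supports, then
\begin{equation}\label{tr2}
\Big|\int_\Omega\eta'\mu\,(\partial_1^2-\partial_2^2)g\Big|\le\sqrt{T(\eta)T(\eta')} .
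\end{equation}
\end{prop}

\subsubsection{Separation}
Let $\Gamma=2+\sup|x||\nabla U(x)|$, and let $r_i$ be the largest $r\le\dd(a_i)$ such that
\[
|x-a_i|\,|Du(x)|\le\Gamma\quad\text{in }B(a_i,r).
\]
By Proposition \ref{P.core}, $r_i/\ep\to\infty$. Also $|Du|\ge c/\ep$ in every core, so $B(a_i,r_i)$ meets no other core, and $r_i\le|a_i-a_j|$ for $j\neq i$. Let $\beta_i$ be the value of $h$ at some point of $\partial B(a_i,r_i/2)$.

Fix an auxiliary sequence $\bar h\ge\hex$ with $1\ll\bar h\ll\ep^{-2}$, and set
\[
M=\max\Big(\bar h,\ \sup\big\{|h(x)|:x\notin\textstyle\bigcup_iB(a_i,r_i/4)\big\}\Big).
\]
Then $|\beta_i|\le M$ and $1\ll M\ll\ep^{-2}$. Let $\eta_i=\eta_0(|x-a_i|/r_i)$, where $0\le\eta_0\le1$ is a fixed smooth function equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Write $T_i=T(\eta_i)$.

\begin{prop}\label{P.sep}
For all $i\ne j$,
\begin{gather}
c\,\dd(a_i)^{-2}\le T_i\le2\pi d_i\beta_i+o(M),\label{one}\\
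(2\pi-o(1))\,K_2(|a_i-a_j|)\le\sqrt{T_iT_j}.\label{two}
\end{gather}
\end{prop}

In particular $T_i\le CM$. We can therefore fix $s=c_2M^{-1/2}$, with a constant $0<c_2\le\frac12$, so that
\begin{equation}\label{sep}
|a_i-a_j|\ge8s\quad(i\neq j),\qquad\dd(a_i)\ge8s .
\end{equation}
Note that $s/\ep\to\infty$ and $Ns^2\le C$. We write
\[
\Omega_s=\bar\Omega\setminus\textstyle\bigcup_iB(a_i,s),\qquad B_i=B(a_i,4s).
\]

\subsubsection{The induced field}
So far $M$ is an unknown quantity. The last ingredient compares it with the applied field.

\begin{prop}\label{P.field}
We have $M\le(1+o(1))\bar h$ and $r_i\ge M^{-C}$. Moreover,
\begin{gather}
-o(M)\le h\le\bar h+C+C\dd(x)/s\qquad\text{in }\Omega_s,\label{f1}\\
\min_{\partial B_i}h-C\log\frac{8s}{|x-a_i|}\le h\le\max_{\partial B_i}h+C\log\frac{8s}{|x-a_i|}\qquad\text{in }B_i.\label{f2}
\end{gather}
\end{prop}

\subsection{Proof of Theorem \ref{T}}
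By \eqref{lin} and \eqref{hmu},
\[
2\pi\sum_id_i=\int_\Omega h+\int_{\partial\Omega}\sigma j\cdot\tau\ge\hex|\Omega|-C/\ep,
\]
where $\tau$ is the unit tangent. This is the lower bound in (iii). For the other assertions we pass to a subsequence and distinguish two cases. Let $I=\{i:d_i=-1\}$.

\medskip
{\bf Case 1}: $\hex\to\infty$. Take $\bar h=\hex$. Then $M=(1+o(1))\hex$, and (ii) follows from \eqref{sep}. More precisely, \eqref{one} and \eqref{two} give $K_2(|a_i-a_j|)\le(1+o(1))\hex$, which is the explicit bound stated after the theorem.

{\em Step 1: there are no antivortices.} The point at which $\beta_i$ is evaluated lies in $\Omega_s\cup B_i$. Since $r_i\ge M^{-C}$, \eqref{f2} gives
\begin{equation}\label{betalow}
\beta_i\ge\min_{\Omega_s}h-C\log M .
\end{equation}
By \eqref{f1} and \eqref{one}, $T_i=o(M)$ for $i\in I$. By \eqref{two}, the points $a_i$, $i\in I$, are then separated by $\omega s$, for some $\omega\to\infty$ with $\omega s\le1$.

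Let $\cG_\Omega$ be the Dirichlet Green function of $-\dv(\sigma\nabla\,\cdot)+1$ in $\Omega$, and let $z$ solve the homogeneous equation with boundary value $1$. Then
\begin{equation}\label{rep}
h(x)=\hex z(x)+\int_\Omega\cG_\Omega(x,y)\hmu(y)\,dy .
\end{equation}
The boundary H\"older estimate and the Harnack inequality give $z\ge c$. Comparison with a large disc gives $0<\cG_\Omega\le C\log(C/|x-y|)$.

Let $x\in\Omega_s$. Then $\cG_\Omega(x,\cdot)$ is a positive solution of the homogeneous equation in $B(a_i,s)$. By the Harnack and H\"older estimates, it equals $(1+O((\ep/s)^\gamma))\,\cG_\Omega(x,a_i)$ on the $i$th core. By \eqref{hmu}, this core contributes $(2\pi d_i+o(1))\,\cG_\Omega(x,a_i)$ to \eqref{rep}. Discarding the positive contributions, we find
\[
h(x)\ge c\,\hex-C\sum_{i\in I}\log\frac C{|x-a_i|}\ge c\,\hex-C\log M-C(\omega s)^{-2}=(c-o(1))\hex .
\]
By \eqref{betalow}, $\beta_i\ge cM$ for every $i$. If $d_i=-1$, then \eqref{one} gives $T_i<0$, which is impossible. This proves (i).

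{\em Step 2: the number of vortices.} The layer $\{\dd<s\}$ contains no core, so $\sigma$ is smooth there. Let $\zeta$ solve $\dv(\sigma\nabla\zeta)=0$ in the layer, with $\zeta=0$ on $\partial\Omega$ and $\zeta=1$ on $\{\dd\ge s\}$. Then $0\le\zeta\le1$, and $\int\sigma|\nabla\zeta|^2\le C/s$ by comparison with $\min(1,\dd/s)$. Testing \eqref{lin} with $\zeta$ gives
\[
2\pi N=\int_\Omega\sigma\nabla\zeta\cdot\nabla(h-\hex)+\int_\Omega\zeta h .
\]
The first integral equals $\int_{\{\dd=s\}}(h-\hex)\,\sigma\,\nabla\zeta\cdot\nabla\dd$. The weight $\sigma\nabla\zeta\cdot\nabla\dd$ is nonnegative and has total mass $\int\sigma|\nabla\zeta|^2$, while $h-\hex\le C$ on this curve by \eqref{f1}. So the first integral is at most $C/s$. By \eqref{f1} and \eqref{f2}, the second is at most $\hex|\Omega|+C/s+CNs^2$. Since $1/s\le C\sqrt{\hex}$, this proves (iii).

\medskip
{\bf Case 2}: $\hex\to h_0\in[0,\infty)$. We may assume that $N\ge1$. Then $\min_ir_i\ge c$. Otherwise, along a subsequence, we could take $\bar h=\log(1/\min_ir_i)$ and contradict the bound $r_i\ge M^{-C}$.

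It follows that $N$ is bounded. Along a subsequence, $N$ and the $d_i$ are constant, and the $a_i$ converge to distinct points $a_i^*\in\Omega$. By \eqref{rep}, $h$ is bounded in $W^{1,p}(\Omega)$ for $p<2$, and it is locally bounded and equicontinuous away from these points. There $\sigma\to1$, by the Caccioppoli inequality and Lemma \ref{L.grad} below. Hence
\[
h\to h_*=h_0z_0+2\pi\sum_id_iG(\cdot,a_i^*),
\]
where $z_0>0$ and $G$ are the functions $z$ and $\cG_\Omega$ for $\sigma\equiv1$. By the maximum principle, $0<G(x,y)$, and $\cK(x-y)-G(x,y)$ is smooth and strictly positive in $\Omega\times\Omega$.

Suppose that $I\ne\emptyset$. We move all the antivortices together, by taking $\eta=\sum_{i\in I}\eta_i$. By Lemma \ref{L.local} below, the first integral in \eqref{Tdef} tends to zero. The same lemma shows that $\eta\mu$ has bounded mass, converges weakly to $-2\pi\sum_I\delta_{a_i^*}$, and tends to zero uniformly away from these points. Thus $g\to g_*=-2\pi\sum_I\cK(\cdot-a_i^*)$ away from them. Near $a_i^*$, $i\in I$, we have $(1-\Delta)(h-g)=0$, so $h-g$ converges uniformly there. Consequently
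\[
T(\eta)\to-2\pi\sum_{i\in I}(h_*-g_*)(a_i^*).
\]
This limit is strictly negative, because
\[
h_*-g_*=h_0z_0+2\pi\sum_{l\notin I}G(\cdot,a_l^*)+2\pi\sum_{l\in I}\big(\cK(\cdot-a_l^*)-G(\cdot,a_l^*)\big)>0 .
\]
This contradicts \eqref{tr1}, so $I=\emptyset$.

If $h_0=0$, the same argument with the signs reversed excludes positive vortices, contrary to $N\ge1$. So $h_0>0$. Now (ii) and (iii) follow from $r_i\ge c$ and $N\le C$. \qed

\section{Vortex cores and currents}\label{S.core}

By solving a Dirichlet problem for $\Delta B=h$ and setting $A=\nabla^\perp B$, we obtain in $\Omega\cap B(x,r)$, for small $r$, a gauge with $\dv A=0$, with $A\cdot\nu=0$ on $\partial\Omega$, and with
\[
r^{-1}\|A\|_\infty+r^{-1/2}\|\nabla A\|_{L^4}\le C\sup_{\Omega\cap B(x,2r)}|h| .
\]
Local elliptic estimates for $u$ are always applied in such a gauge.

We use three results about solutions of
\begin{equation}\label{entire}
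-\Delta u_0=(1-|u_0|^2)u_0\quad\text{in }\R^2,\qquad\int_{\R^2}(1-|u_0|^2)^2<\infty .
\end{equation}
By \cite{BMR}, $|u_0|\to1$ at infinity, and the integral equals $2\pi d^2$, where $d$ is the degree at infinity. By \cite{Mi}, if $d=\pm1$, then $u_0$ is $U$ or $\bar U$ up to a translation and a constant phase. By \cite[Theorem 1.1]{LZ}, the same conclusion holds if $u_0$ is nonconstant and stable under compactly supported variations.

\begin{proof}[Proof of Proposition \ref{P.core}]
The bound $|u|\le1$ follows from the maximum principle. Let $m=\|Du\|_\infty$. Since $|\nabla h|=|j|\le m$, we have $|h-\hex|\le Cm$. At the scale $r=\min(\ep,\|h\|_\infty^{-1/2})$, the equation for $u$ has bounded coefficients. The $W^{2,4}$ estimate for the Neumann problem gives
\[
m\le C/r\le C/\ep+C(\hex+m)^{1/2}.
\]
Hence $m\le C/\ep$ and $\ep^2\|h\|_\infty\to0$.

Take any sequence of points $x\in\bar\Omega$. In local gauges $\ep A(x+\ep\,\cdot)\to0$, and a subsequence of $u(x+\ep\,\cdot)$ converges in $C^1_{loc}$ to a solution $u_0$ of the equation in \eqref{entire}. It is defined in the plane, or in a half-plane with the Neumann condition. Suppose that $|u(x)|\le\frac12$. Then $|u_0(0)|\le\frac12$, and \eqref{H} gives $0<\int(1-|u_0|^2)^2\le E$.

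In the case of a half-plane, even reflection produces a solution of \eqref{entire} whose degree is zero by symmetry. This contradicts \cite{BMR}. So $u_0$ is defined in the plane, and $d\neq0$. It inherits stability from the variations of $(u,A)$ that leave $A$ fixed, and by \cite{LZ} it is $U$ or $\bar U$ up to the symmetries. If $E<8\pi$, then $d=\pm1$ and \cite{Mi} suffices. Since the points $x$ were arbitrary and $U$ has a single, nondegenerate zero, the remaining assertions follow.
\end{proof}

The next estimate is of the type proved in \cite{BBH}.

\begin{lemma}\label{L.grad}
Let $r\ge\ep$, and suppose that $B=B(x,2r)\subset\Omega$, that $|u|\ge\frac12$ in $B$, and that $r^2\sup_B|h|+\int_B|j|^2\le\Theta$. Then in $B(x,r)$, with $C=C(\Theta)$,
\[
|Du|\le\frac Cr,\qquad[j]_{C^{1/2}}\le\frac C{r^{3/2}},\qquad P\le\frac{C\ep^2}{r^2},\qquad|\nabla P|\le\frac{C\ep}{r^2}.
\]
\end{lemma}

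\begin{proof}
Rescale to $x=0$ and $r=1$, and write $\ep'=\ep/r$. Suppose first that $|Du|\le C$ in some ball. From
\begin{equation}\label{Peq}
-\ep'^2\Delta P+2|u|^2P=2\ep'^2|Du|^2
\end{equation}
and an exponential barrier, we get $P\le C\ep'^2$ in any smaller ball. Then $|\Delta P|\le C$, and $|\nabla P|\le C\ep'$ by interpolation. The right-hand side of the equation for $u$ is now bounded, so $u$ is bounded in $W^{2,4}$ and $j$ in $C^{1/2}$. This argument needs only an upper bound on $\ep'$.

It remains to bound $(2-|y|)|Du(y)|$ in $B(0,2)$. If this is impossible, choose points $y_n$ at which the maximum is attained and tends to infinity, and rescale around $y_n$ by the length $|Du(y_n)|^{-1}$. The new solutions satisfy $|Du(0)|=1$, and $|Du|\le2$ on balls that exhaust the plane. Their magnetic fields tend to zero. Their parameters $\ep''$ are bounded, by Proposition \ref{P.core}. By the first paragraph, a subsequence converges in $C^1_{loc}$ to $u_0=\rho_0e^{i\vartheta_0}$, where
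\[
\tfrac12\le\rho_0\le1,\qquad|\nabla u_0(0)|=1,\qquad\dv(\rho_0^2\nabla\vartheta_0)=0,\qquad\nabla\vartheta_0\in L^2(\R^2).
\]
The Caccioppoli and Poincar\'e inequalities bound the integral of $|\nabla\vartheta_0|^2$ over $B(0,t)$ by a multiple of its integral over $B(0,2t)\setminus B(0,t)$. Hence $\vartheta_0$ is constant. If $\ep''\to0$, then $\rho_0\equiv1$. Otherwise $\rho_0$ is a bounded superharmonic function in the plane, and so it is constant. Both cases contradict $|\nabla u_0(0)|=1$.
\end{proof}

We also need the fact that the force on a vortex vanishes.

\begin{lemma}\label{L.force}
Let $1<R\le\infty$, and let $r\to0$ with $r/\ep\to\infty$. Suppose that $a_i$ is the only zero in $B(a_i,r)$. Let $\beta\in\R$ satisfy $r^2\beta\to\lambda$, and put $H(y)=h(a_i+ry)-\beta$. Assume that $|H|\le C\log(2/|y|)$ for $|y|\le1$. Assume also, for each compact $F\subset B(0,R)\setminus\{0\}$, that $a_i+rF$ eventually lies in $\Omega$ and meets no core, and that $\|\nabla H\|_{L^2(F)}$ and $r^2\sup_{a_i+rF}|h|$ are bounded. Then, along a subsequence, $d_i=d$ and
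\[
H\to H_0=-d\log|y|+H_1,\qquad r|Du(a_i+r\,\cdot)|\to|\nabla H_0|,
\]
in $C^1_{loc}$ and $C^0_{loc}$ of $B(0,R)\setminus\{0\}$ respectively, where
\[
\Delta H_1=\lambda\quad\text{in }B(0,R),\qquad\nabla H_1(0)=0 .
\]
\end{lemma}

\begin{proof}
Lemma \ref{L.grad} gives the convergence, and shows that $\sigma\to1$ locally uniformly away from the origin. Since $\dv(\sigma\nabla H)=r^2h$ there, we get $\Delta H_0=\lambda$. The logarithmic bound shows that the singularity of $H_0$ is a multiple of $\log|y|$. Integrating \eqref{lin} over a small disc identifies this multiple as $-d$.

The flux of $\mathsf S+(-\frac12\beta^2)\mathrm{Id}$ through any circle around $a_i$ is zero. By Lemma \ref{L.grad}, $r^2$ times this tensor converges, away from the origin, to
\[
-\Big(\nabla H_0\otimes\nabla H_0-\tfrac12|\nabla H_0|^2\,\mathrm{Id}-\lambda H_0\,\mathrm{Id}\Big).
\]
The flux of the limit through $\{|y|=t\}$ thus vanishes for all small $t$. As $t\to0$, this flux tends to $2\pi d\,\nabla H_1(0)$.
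\end{proof}

\section{The trace formula}\label{S.trace}

In this section we prove Proposition \ref{P.trace}. The second variation in the direction $(\varphi,\alpha)$ is
\[
Q(\varphi,\alpha)=\int_\Omega|D\varphi-i\alpha u|^2-2\alpha\cdot\langle i\varphi,Du\rangle+(\curl\alpha)^2+\frac{2\langle u,\varphi\rangle^2-P|\varphi|^2}{\ep^2}.
\]
We denote the associated symmetric bilinear form by $Q[\cdot,\cdot]$, and we write $h_k=\partial_kh$. The fields
\[
\xi_k=(D_ku,\ h\,e_k^\perp)=(\partial_ku,\partial_kA)-(iA_ku,\nabla A_k),\qquad k=1,2,
\]
are differences of an infinitesimal translation and an infinitesimal gauge transformation. Hence $Q[\xi_k,\cdot]$ vanishes on variations with compact support in $\Omega$.

\begin{proof}[Proof of Proposition \ref{P.trace}]
{\em Step 1: localized translations.} Subtracting $Q[\xi_k,\eta^2\xi_k]=0$ from $Q(\eta\xi_k)$ gives
\[
Q(\eta\xi_k)=\int_\Omega|\nabla\eta|^2|D_ku|^2+h^2(\partial_k\eta)^2 .
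\]
For a smooth vector field $b$,
\[
Q[(\varphi,\alpha),(0,b)]=\int_\Omega\curl\alpha\,\curl b-b\cdot\big(\langle iu,D\varphi-i\alpha u\rangle+\langle i\varphi,Du\rangle\big).
\]
We apply this to $\eta\xi_k$ and subtract $Q[\xi_k,(0,\eta b)]=0$. The result is
\[
Q[\eta\xi_k,(0,b)]=\int_\Omega h\,\partial_k\eta\,\curl b-b\cdot Y_k,\qquad Y_k:=j_k\nabla\eta+h_k\nabla^\perp\eta .
\]
Altogether,
\begin{equation}\label{Qb}
Q\big(\eta\xi_k+(0,b)\big)=\int_\Omega|\nabla\eta|^2|D_ku|^2+(h\,\partial_k\eta+\curl b)^2+|u|^2|b|^2-2b\cdot Y_k .
\end{equation}

{\em Step 2: choice of $b$.} Since $j=-\nabla^\perp h$, we have $|Y_k|^2=|j|^2|\nabla\eta|^2$ and $\nabla^\perp j_k=\nabla h_k-(\Delta h)e_k$. Therefore
\[
q_k:=h\,\partial_k\eta+\curl Y_k=\mu\,\partial_k\eta+2\nabla h_k\cdot\nabla\eta+h_k\Delta\eta .
\]
Define on $\R^2$
\[
f_k=\partial_kg-\eta h_k,\qquad b_k=Y_k+\nabla^\perp f_k .
\]
These are smooth, decay exponentially, and depend linearly on $\eta$. From $(1-\Delta)g=\eta\mu$ and $(1-\Delta)h=\mu$ we get $(1-\Delta)f_k=q_k$. It follows that
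\[
h\,\partial_k\eta+\curl b_k=f_k,\qquad|b_k|^2-2b_k\cdot Y_k=|\nabla f_k|^2-|Y_k|^2 .
\]
Now set
\[
\mathcal B_k(\eta)=Q\big(\eta\xi_k+(0,b_k)\big)+\int_{\R^2}P|b_k|^2+\int_{\R^2\setminus\Omega}f_k^2 .
\]
By stability, $\mathcal B_k$ is a nonnegative quadratic form in $\eta$. By \eqref{Qb} and the convention that $P=1$ outside $\Omega$,
\begin{equation}\label{Bk}
\mathcal B_k(\eta)=\int_\Omega|\nabla\eta|^2\big(|D_ku|^2-|j|^2\big)+\int_{\R^2}|\nabla f_k|^2+f_k^2 .
\end{equation}

{\em Step 3: the trace.} The last integral equals $\int f_kq_k=\int\partial_kg\,q_k-\int\eta h_kq_k$. Because $h_k(2\nabla h_k\cdot\nabla\eta+h_k\Delta\eta)=\dv(h_k^2\nabla\eta)$,
\[
\sum_k\int\eta h_kq_k=\int\eta\mu\,\nabla\eta\cdot\nabla h-\int|\nabla\eta|^2|j|^2 .
\]
Next, $\int\partial_kg\,q_k=\int f_k\,\partial_k(\eta\mu)$ by the symmetry of $1-\Delta$, and $\sum_k\partial_kf_k=g-\eta h-\nabla\eta\cdot\nabla h$. Thus
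\[
\sum_k\int\partial_kg\,q_k=\int\eta\mu\,(\eta h-g)+\int\eta\mu\,\nabla\eta\cdot\nabla h .
\]
Inserting both formulas in \eqref{Bk} gives the identity
\[
\mathcal B_1(\eta)+\mathcal B_2(\eta)=T(\eta).
\]
Outside $\supp\eta$ we have $b_k=\nabla^\perp\partial_kg$, so \eqref{tr1} follows from the definition of $\mathcal B_k$.

{\em Step 4: the off-diagonal terms.} Let $\eta'$ have support disjoint from that of $\eta$, and mark the corresponding objects with a prime. On the support of $q_k$ we have $f_k'=\partial_kg'$, and on the support of $\eta'$ we have $f_k=\partial_kg$. Polarizing \eqref{Bk}, we find
\[
\mathcal B_k[\eta,\eta']=\int f_k'q_k=\int\partial_kg'\,q_k=\int f_k\,\partial_k(\eta'\mu)=-\int\eta'\mu\,\partial_k^2g .
\]
By the Cauchy-Schwarz inequality, $\sum_k|\mathcal B_k[\eta,\eta']|\le\sqrt{T(\eta)T(\eta')}$. This proves \eqref{tr2}.
\end{proof}

\section{Separation of vortices}\label{S.sep}

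We first record what the definition of $r_i$ implies.

\begin{lemma}\label{L.local}
Write $t=\max(|x-a_i|,\ep)$. Then $r_i^2|\beta_i|\le C$, and $|h-\beta_i|\le C\log(2r_i/t)$ in $B(a_i,r_i)$. In $B(a_i,r_i/2)$,
\[
0\le|Du|^2-|j|^2\le C\ep^2t^{-4},\qquad|\mu|\le C\ep t^{-3}.
\]
Consequently
\begin{equation}\label{moments}
m_i:=\int\eta_i\mu=2\pi d_i+o(1),\qquad\int|\eta_i\mu|\le C,\qquad\int|x-a_i||\eta_i\mu|=o(r_i).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $h-\beta_i$ follows from $|\nabla h|\le|Du|\le C/t$. Integrating \eqref{lin} over $B(a_i,r_i/2)$ shows that the integral of $h$ over this disc is bounded. Hence $r_i^2|\beta_i|\le C$, and so $|h|\le Ct^{-2}$.

For $t\le4R_0\ep$, the two pointwise bounds follow from Proposition \ref{P.core}. For $4R_0\ep\le t\le r_i/2$, Lemma \ref{L.grad} in $B(x,t/2)$ gives $P\le C\ep^2t^{-2}$ and $|\nabla|u||\le C\ep t^{-2}$. We then use
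\[
|Du|^2-|j|^2=|\nabla|u||^2+P\,\frac{|j|^2}{|u|^2},\qquad|\mu|\le2|\nabla|u||\,|Du|+|h|P .
\]
Finally, $\mu-\hmu=\curl((1-\sigma)j)$, so the integral of $\mu$ over $B(a_i,r_i/8)$ is $2\pi d_i+O(\ep^2/r_i^2)$. Together with the bound on $|\mu|$, this gives \eqref{moments}.
\end{proof}

The next lemma says that, if $r_i$ is too small, something must be present at a comparable distance from $a_i$.

\begin{lemma}\label{L.liouville}
Let $H(y)=h(a_i+r_iy)-\beta_i$. There is no subsequence and choice of $i$ for which all of the following hold:
\[
r_i^2M\to0,\qquad\frac{\dd(a_i)}{r_i}\to\infty,\qquad\min_{j\ne i}\frac{|a_i-a_j|}{r_i}\to\infty,
\]
\begin{equation}\label{growth}
\sup_{R>1}\ \limsup_{n\to\infty}\int_{1\le|y|\le R}\frac{|\nabla H|^2}{|y|^4}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that they hold. Since $r_j\le|a_i-a_j|$, the discs $B(a_j,r_j/4)$ with $j\ne i$ move off to infinity in the variable $y$. Thus $|h|\le M$ on each set $\{\frac14\le|y|\le R\}$. By Lemma \ref{L.local} and \eqref{growth}, Lemma \ref{L.force} applies with $r=r_i$, $R=\infty$ and $\lambda=0$.

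The field $\nabla H_1$ is harmonic in the plane, and $|\nabla H_1|^2|y|^{-4}$ is integrable at infinity. So it is constant, and it vanishes because $\nabla H_1(0)=0$. Hence $r_i|Du|\to1$ uniformly on $\partial B(a_i,r_i)$. But $r_i<\dd(a_i)$, so the maximality of $r_i$ gives a point of this circle where $r_i|Du|=\Gamma\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.sep}]
Let $g_i=\cK*(\eta_i\mu)$ and $r=r_i/8$.

{\em Step 1: an upper bound for $T_i$.} By Lemma \ref{L.local}, the first integral in \eqref{Tdef} is at most $C\ep^2r_i^{-4}$. On the annulus $r\le|x-a_i|\le2r$, the same lemma and the expansion $\cK=-\frac1{2\pi}\log|x|+O(1)$ give
\[
h-g_i=\beta_i'+O(1),\qquad\text{where }\beta_i':=\beta_i-\frac{m_i}{2\pi}\log\frac1r .
\]
In $B(a_i,r)$ we have $(1-\Delta)(h-g_i)=0$, and $r^2|\beta_i'|\le C$. By the maximum principle, the same estimate therefore holds in all of $B(a_i,2r)$. Hence
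\[
\int\eta_i\mu(\eta_ih-g_i)=\int\eta_i\mu(h-g_i)-\int\eta_i(1-\eta_i)\mu h=m_i\beta_i'+O(1)+O(M\ep/r).
\]
Since $m_i\beta_i'\le m_i\beta_i+C$, we obtain
\begin{equation}\label{Tup}
T_i\le2\pi d_i\beta_i+o(M)+C\ep^2r_i^{-4}.
\end{equation}

{\em Step 2: a lower bound for $T_i$.} Let $r_i/2\le|x-a_i|\le3\operatorname{diam}\Omega$. By \eqref{moments} and $|\nabla^3\cK|\le C|x|^{-3}$,
\[
\nabla^2g_i(x)=2\pi d_i\nabla^2\cK(x-a_i)+o(|x-a_i|^{-2}).
\]
The two eigenvalues of $2\pi\nabla^2\cK(x)$ differ by $K_2(|x|)\ge c|x|^{-2}$ in this range. So \eqref{tr1} implies
\begin{equation}\label{Tlow}
T_i\ge c\int_{r_i/2\le|x-a_i|\le3\operatorname{diam}\Omega}\frac P{|x-a_i|^4}.
\end{equation}
The set $B(a_i,2\dd(a_i))\setminus\Omega$ has area at least $c\,\dd(a_i)^2$, and $P=1$ there. This proves the first inequality in \eqref{one}.

{\em Step 3: $\ep^2r_i^{-4}=o(M)$.} If not, then $r_i^4M\le C\ep^2$ along a subsequence, for some choice of $i$. Put $\ep'=\ep/r_i\to0$. Then $r_i^2M\le C\ep'^2\to0$, and \eqref{Tup} gives $T_i\le C\ep^2r_i^{-4}$. We check the other conditions of Lemma \ref{L.liouville}.

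Step 2 gives $\dd(a_i)\ge cr_i/\ep'$. Next, $1-|U|^2$ is not integrable. By Proposition \ref{P.core}, any other vortex $a_j$ therefore contributes at least $\omega\ep^2|a_i-a_j|^{-4}$ to \eqref{Tlow}, where $\omega\to\infty$. Thus $|a_i-a_j|/r_i\to\infty$.

Finally, in the variable $y=(x-a_i)/r_i$, \eqref{Tlow} gives
\[
\int_{1/2\le|y|\le2R}P\,|y|^{-4}\,dy\le C\ep'^2,
\]
with $C$ independent of $R$. Take $\phi\ge0$ supported in this annulus, with $\phi=|y|^{-4}$ for $1\le|y|\le R$ and $\phi+|\Delta\phi|\le C|y|^{-4}$. Testing \eqref{Peq} with $\phi$, we get
\[
\int\phi|\nabla H|^2\le\int P\big(\ep'^{-2}\phi+\tfrac12|\Delta\phi|\big)\le C .
\]
This is \eqref{growth}, and Lemma \ref{L.liouville} gives a contradiction. Now \eqref{Tup} yields the second inequality in \eqref{one}.

{\em Step 4: two vortices.} Rotate the coordinates so that $a_j-a_i$ is parallel to $e_1$. Since $r_i,r_j\le|a_i-a_j|$, the supports of $\eta_i$ and $\eta_j$ are at distance at least $\frac12|a_i-a_j|$. By \eqref{moments},
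\[
\int\eta_j\mu\,(\partial_1^2-\partial_2^2)g_i=2\pi d_id_jK_2(|a_i-a_j|)+o(|a_i-a_j|^{-2}).
\]
So \eqref{two} follows from \eqref{tr2}.
\end{proof}

\section{The induced field}\label{S.field}

In this section we prove Proposition \ref{P.field}. By the definition of $M$ and Lemma \ref{L.local},
\begin{equation}\label{crude}
|h(x)|\le M+C+C\log^+\frac1{\min_i|x-a_i|}.
\end{equation}
In particular $|h|\le2M$ and $s^2|h|\le1$ in $\Omega_s$.

\subsection{The field near a vortex}
Write $h=G_i+w_i$ in $B_i$, where
\[
-\dv(\sigma\nabla G_i)=\hmu-h,\quad G_i|_{\partial B_i}=0,\qquad\dv(\sigma\nabla w_i)=0,\quad w_i|_{\partial B_i}=h .
\]
By \eqref{crude}, $s\|h\|_{L^2(B_i)}\le C$, so the term $-h$ makes a bounded contribution to $G_i$. For the contribution of $\hmu$ we use \eqref{hmu} and \eqref{green}. This gives
\begin{equation}\label{Gi}
|G_i(x)|\le C\log\frac{8s}{|x-a_i|},\qquad\operatorname*{osc}_{t\le|x-a_i|\le2t}G_i\le C\quad\text{for }4R_0\ep\le t\le s .
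\end{equation}
The maximum principle for $w_i$ now yields \eqref{f2}.

\begin{lemma}\label{L.ri}
We have $r_i\ge sM^{-1/\gamma}$.
\end{lemma}

\begin{proof}
Otherwise $M(r_i/s)^\gamma\le1$ along a subsequence. We claim that this contradicts Lemma \ref{L.liouville}. Its first three conditions hold by \eqref{sep}, since $r_i/s\to0$.

Since $|w_i|\le2M$, the H\"older estimate shows that the oscillation of $w_i$ on $B(a_i,2t)$ is at most $CM(t/s)^\gamma\le C(t/r_i)^\gamma$. We may assume that $\gamma\le1$. By \eqref{Gi} and the Caccioppoli inequality, for each fixed $\varrho\ge1$ and large $n$,
\[
\int_{\varrho\le|y|\le2\varrho}|\nabla H|^2\le C\varrho^2,
\]
where $H(y)=h(a_i+r_iy)-\beta_i$. Summing over dyadic $\varrho$ gives \eqref{growth}.
\end{proof}

\subsection{A maximum principle with steep barriers}
Fix $\varrho_0>0$ such that $\Omega$ has an exterior disc of radius $\varrho_0$ at every boundary point. Let $\phi(x)=|x-p|-\varrho_0$, where $p$ is the center of such a disc. Then $\phi\ge0$, $|\nabla\phi|=1$ and $|\nabla^2\phi|\le1/\varrho_0$ in $\bar\Omega$.

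\begin{lemma}\label{L.touch}
There are constants $\Lambda$ and $C$ with the following property. Fix a sign $\pm$ and $\theta>0$. For large $n$ and every such $\phi$, any point $x_0$ at which $\pm h-\Lambda\phi/s$ attains its maximum over $\Omega_s$ satisfies
\[
\pm h(x_0)\le\max(\theta M,\ \pm\hex+C).
\]
\end{lemma}

\begin{proof}
The sign of $\hex$ plays no role in this proof. By the symmetry $(u,A,\hex)\mapsto(\bar u,-A,-\hex)$, it is enough to treat the sign $+$. Maximality means that
\begin{equation}\label{touch}
h(x)\le h(x_0)+\Lambda\,\frac{\phi(x)-\phi(x_0)}s\qquad\text{for }x\in\Omega_s .
\end{equation}

Suppose first that $\dd(x_0)\le\kappa s$, where $\kappa$ is a small constant. Let $\bar x$ be the nearest boundary point, and let $m=(h(x_0)-\hex)_+$. The set $\Omega\cap B(\bar x,s)$ lies in $\Omega_s$. In this set $h-\hex\le m+2\Lambda$ and $s^2|\dv(\sigma\nabla h)|\le1$, while $h-\hex$ vanishes on $\partial\Omega$. The comparison principle and the boundary H\"older estimate give $m\le C\kappa^\gamma(m+2\Lambda+1)$. Fixing $\kappa$ so that $C\kappa^\gamma\le\frac12$, we get $m\le2\Lambda+1$, as required.

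It remains to exclude a subsequence with $\dd(x_0)>\kappa s$ and $h(x_0)>\theta M$. We may assume that
\[
s^2h(x_0)\to\lambda\in(0,1],\qquad\nabla\phi(x_0)\to e,\qquad\min_i|x_0-a_i|/s\to l\in[1,\infty].
\]

{\bf Case 1}: $l>1$. The function $H(y)=h(x_0+sy)-h(x_0)$ is defined in a fixed disc around the origin whose image lies in $\Omega_s$. It is bounded above by \eqref{touch}, and $H(0)=0$. By the Harnack inequality it is bounded in a smaller disc. By the Caccioppoli inequality and Lemma \ref{L.grad}, a subsequence converges near the origin to a solution of $\Delta H_0=\lambda>0$. But $H_0(y)\le\Lambda e\cdot y$ with equality at $y=0$, which is impossible.

{\bf Case 2}: $l=1$. Let $a_i$ be the vortex nearest to $x_0$, and assume that $(x_0-a_i)/s\to y_0$, so that $|y_0|=1$. By \eqref{touch}, $w_i\le h(x_0)+5\Lambda$ on $\partial B_i$, and hence in $B_i$. By \eqref{Gi}, $w_i(x_0)\ge h(x_0)-C$. The Harnack inequality shows that $w_i-h(x_0)$ is bounded in $B(a_i,3s)$. Using \eqref{Gi} and the Caccioppoli inequality, we can therefore apply Lemma \ref{L.force} with $r=s$, $R=3$ and $\beta=h(x_0)$.

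Let $F(y)=H_1(y)-\Lambda e\cdot y$. In the limit, \eqref{touch} gives
\[
F(y)\le F(y_0)+d\log|y|\le F(y_0)+\log2\qquad\text{for }1\le|y|\le2 .
\]
Since $\Delta F=\lambda>0$, the last bound holds in all of $B(0,2)$. So $F(y_0)+\log2-F$ is nonnegative in $B(0,2)$, equals $\log2$ at $y_0$, and has Laplacian bounded by $1$. The Harnack inequality and the interior gradient estimate give $|\nabla F(0)|\le C_*$, where $C_*$ is an absolute constant. On the other hand $\nabla H_1(0)=0$, so $|\nabla F(0)|=\Lambda$. The choice $\Lambda=C_*+1$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.field}]
Given $x\in\Omega_s$, choose the exterior disc at a boundary point nearest to $x$, so that $\phi(x)=\dd(x)$. Since $\phi\ge0$ and $\theta$ is arbitrary, Lemma \ref{L.touch} gives
\[
-o(M)-\Lambda\dd(x)/s\le h(x)\le\max\big(o(M),\ \hex+C\big)+\Lambda\dd(x)/s .
\]
As $1/s=C\sqrt M$, it follows that $|h|\le\bar h+o(M)$ in $\Omega_s$. By \eqref{f2} and Lemma \ref{L.ri}, the same bound, increased by $C\log M$, holds outside the discs $B(a_i,r_i/4)$. Thus $M\le\bar h+o(M)$, that is, $M\le(1+o(1))\bar h$. The displayed inequality now implies \eqref{f1}. The bound $r_i\ge M^{-C}$ follows from Lemma \ref{L.ri}, and \eqref{f2} was proved above.
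\end{proof}

\section{Local minimizers}\label{S.min}

\begin{proof}[Proof of Proposition \ref{P.H}]
(a) If the statement fails, there is a sequence of $R$-minimizing solutions, with $R\to\infty$, $\ep\to0$ and $\ep^2\hex\to0$, for which the integral in \eqref{H} exceeds $7$ at some points $x$. We blow up at these points as in the proof of Proposition \ref{P.core}; that step did not use \eqref{H} or stability.

The limit $u_0$ minimizes the energy under compactly supported perturbations, in the plane or in a half-plane with free boundary values. In the second case its even reflection has the same property in the plane, as one sees by restricting a competitor to the two halves. By \cite{Sa,Mi}, such a map is constant, or equals $U$ or $\bar U$ up to the symmetries. Hence $\int(1-|u_0|^2)^2\le2\pi<7$, a contradiction.

(b) We have $\int_\Omega|\mathsf S|+\|h\|_{H^1}^2\le C|\log\ep|$. If $\dd(x)\ge\ep^{1/2}$, put $p=x$, let $X(y)=y-p$, and consider radii $r\in(\ep^{3/4},\ep^{1/2})$. Otherwise let $p$ be the nearest boundary point and consider $r\in(\ep^{1/3},\ep^{1/4})$. In this case we straighten the boundary to obtain a vector field $X$ tangent to $\partial\Omega$, with $X(p)=0$ and $\nabla X=\mathrm{Id}+O(|y-p|)$.

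In both cases we can choose $r$ so that $r\int_{\Omega\cap\partial B(p,r)}|\mathsf S|\le C$. Now integrate $\dv(\mathsf SX)$ over $\Omega\cap B(p,r)$. There is no contribution from $\partial\Omega$, and $\operatorname{tr}\mathsf S=h^2-P^2/2\ep^2$. Therefore
\[
\int_{\Omega\cap B(p,r)}\frac{P^2}{2\ep^2}\le C+Cr\int_\Omega|\mathsf S|+Cr\|h\|_{L^4}^2\le C .
\]
Finally, $B(x,L\ep)\subset B(p,r)$ for small $\ep$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.max}]
The upper bound follows from Theorem \ref{T} and Proposition \ref{P.H}(a). For the lower bound we may treat two ranges of fields separately. We use \eqref{lin} and \eqref{hmu}, which apply to any solution described by Theorem \ref{T}.

If $\hex\ge\ep^{-1/13}$, take a global minimizer. Its energy is $o(\hex^2)$ by \cite[Theorem 8.1]{SS07}, so $\|h-\hex\|_{H^1}=o(\hex)$. Testing \eqref{lin} with a fixed $\zeta\in C_c^\infty(\Omega;[0,1])$ gives $(2\pi+o(1))N\ge\hex(\int\zeta-o(1))$. Hence $N\ge(1-o(1))N^*$.

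If $\hex\le\ep^{-1/13}$, let $N_0$ be the integer part of $\frac{\hex}{2\pi}(|\Omega|-\hex^{-1/4})$. We use the local minimizer of \cite[Theorem 1.1 and Section 5]{CJ}. It is in the Coulomb gauge, and its energy is at most $C(\hex^2+\hex|\log\ep|)\le\ep^{-1/5}$. Write $Ju=\det\nabla u$. There are points $p_1,\dots,p_{N_0}$ with $\dd(p_l)\ge\hex^{-1/3}$, and a number $\ep^{99/100}\le\tau_\ep\le C\ep^{49/100}$, such that
\[
\Big\|Ju-\pi\sum_l\delta_{p_l}\Big\|_{\dot W^{-1,1}}\le\frac{\tau_\ep}2 .
\]
Moreover, $(u,A)$ minimizes the energy among the pairs in this gauge for which the same norm is at most $\tau_\ep$.

Suppose that $u'$ has lower energy and equals $u$ outside a disc $B$ of radius $R\ep$. By truncation we may assume that $|u'|\le1$. Since $|Du|+|A|\le C/\ep$, we get $\|\nabla u'\|_{L^2(B)}\le C$, and so
\[
\|Ju'-Ju\|_{\dot W^{-1,1}}\le\tfrac12\|\langle iu',\nabla u'\rangle-\langle iu,\nabla u\rangle\|_{L^1}\le C\ep\ll\tau_\ep .
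\]
Thus $(u',A)$ is admissible, a contradiction. So $(u,A)$ is $R$-minimizing, and Theorem \ref{T} applies to it.

It remains to count its zeros. We have $\hmu-2Ju=\curl((\sigma-1)j+PA)$, and the field in parentheses has $L^1$ norm at most $C\|P\|_{L^2}(\|j\|_{L^2}+\|A\|_{L^2})\le C\ep^{4/5}$. The function $\min(1,\hex\dd)$ equals $1$ on the cores and at the points $p_l$. Testing with it gives $|N-N_0|\le C\hex(\tau_\ep+\ep^{4/5})\to0$. Hence $N=N_0=(1-o(1))N^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.perm}]
By Proposition \ref{P.H}(b) and Theorem \ref{T}, $u$ has no zeros and $|u|>\frac12$. Then $\hmu=0$, so \eqref{lin} gives $h=0$, and $j=0$. Since $\Omega$ is simply connected, $(u,A)$ is gauge equivalent to $(|u|,0)$. Integrating the equation $-\Delta|u|=\ep^{-2}P|u|\ge0$ with the Neumann condition gives $P=0$.
\end{proof}

\end{document}
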